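\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\wX}{\widetilde X}
\newcommand{\wY}{\widehat Y}
\newcommand{\bG}{\overline G}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\bad}{bad}
\DeclareMathOperator{\ch}{ch}

\title[]{The Tracy--Widom law for the spectral gap of negatively curved surface covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

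\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed orientable surface of negative curvature, and let $\lambda_0$ be the bottom of the spectrum of its universal cover. We prove that the lowest new eigenvalues of a uniformly random $n$-sheeted cover of $X$ fluctuate around $\lambda_0$ on the scale $n^{-2/3}$, with the same limit law as the extreme eigenvalues of the Gaussian Orthogonal Ensemble. In particular, the cover has no new eigenvalue in $[0,\lambda_0]$ with probability tending to $0.83\ldots$, and closed hyperbolic surfaces with $\lambda_1>1/4$ exist in every large genus.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X=\Gamma\backslash\wX$ be a closed, connected, orientable surface of genus $g\ge2$, with a smooth metric of strictly negative curvature. A homomorphism $\phi_n:\Gamma\to\mathcal S_n$ defines an $n$-sheeted Riemannian cover $X_n$ of $X$, and we choose $\phi_n$ uniformly at random. The \emph{new} eigenvalues $\lambda_1(X_n)\le\lambda_2(X_n)\le\cdots$ are those of the Laplacian on the orthogonal complement of the functions lifted from $X$.

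Let $\lambda_0>0$ be the bottom of the spectrum of $\wX$, let $H$ be its heat kernel, and let $\F$ be a bounded fundamental domain. By the local limit theorem of Ledrappier--Lim \cite{LL}, there is $\beta>0$ such that
\begin{equation}\label{beta}
\int_\F H(t,x,x)\dd x\sim\frac{\beta\,e^{-\lambda_0t}}{2\sqrt\pi\,t^{3/2}}\qquad(t\to+\infty).
\end{equation}
If $X$ is hyperbolic, then $\lambda_0=1/4$ and $\beta=\pi^2(g-1)$.

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process. It is the limit of $N^{2/3}(\mu_j-2)$, where $\mu_1\ge\mu_2\ge\cdots$ are the eigenvalues of an $N\times N$ GOE matrix with off-diagonal variance $1/N$. The distribution function $F_1$ of $\mathfrak a_1$ is the Tracy--Widom law \cite{TW}. Our main result is the following.

\begin{thm}\label{main}
For every fixed $m$, as $n\to+\infty$,
\[
\Big((\beta n)^{2/3}\big(\lambda_0-\lambda_j(X_n)\big)\Big)_{1\le j\le m}\longrightarrow(\mathfrak a_j)_{1\le j\le m}\qquad\text{in distribution.}
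\]
\end{thm}

Since $F_1$ is continuous and $0<F_1<1$, this determines the size of the spectral gap exactly.

\begin{cor}\label{gap}
Let $\varepsilon_n\ge0$. The equality
\[
\mathrm{Sp}(\Delta_{X_n})\cap[0,\lambda_0-\varepsilon_n]=\mathrm{Sp}(\Delta_X)\cap[0,\lambda_0-\varepsilon_n],
\]
with multiplicities, holds with probability tending to $1$ if and only if $n^{2/3}\varepsilon_n\to+\infty$. For $\varepsilon_n=0$, its probability tends to $F_1(0)=0.83\ldots$
\end{cor}

Take for $X$ the Bolza surface, which has genus $2$ and first nonzero eigenvalue larger than $3$ \cite{Jenni}. A cover with $\lambda_1(X_n)>1/4$ is connected and has genus $n+1$.

\begin{cor}\label{raman}
In every sufficiently large genus, there is a closed hyperbolic surface whose first nonzero eigenvalue is larger than $1/4$.
\end{cor}

Let us compare these statements with earlier work. For hyperbolic $X$, Magee--Naud--Puder \cite{MNP} obtained the gap $3/16-\varepsilon$. In variable curvature, Hide--Moy--Naud \cite{HMN} obtained $\lambda_0/2-\varepsilon$, and showed that strong convergence of the permutation representations gives $\lambda_0-\varepsilon$. Magee--Puder--van Handel \cite{MPV} then proved that strong convergence. The best rate we know of is $1/4-cn^{-b}$, for hyperbolic $X$ and an unspecified $b>0$ depending on $g$. It is due to Hide--Macera--Thomas \cite{HMT}, who also discuss the prediction of Tracy--Widom fluctuations. See \cite{KT} for polynomial bounds on the other eigenvalues.

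Hyperbolic surfaces of large genus with gap $1/4-\varepsilon$ were first constructed by Hide--Magee \cite{HM}, and are typical for the Weil--Petersson measure by Anantharaman--Monk \cite{AM}. Whether $1/4$ can be reached is recorded as an open question in \cite{HP}. For random regular graphs, the Tracy--Widom law is a theorem of Huang--McKenzie--Yau \cite{HMY}, proved by local resampling.

We use the moment method, with closed geodesics of length about $n^{1/3}$. As for Wigner matrices \cite{Sosh,Ok,FS,Sodin}, the main term comes from trivalent graphs in which each edge is traversed twice. There are three obstacles. First, rare subsurfaces called \emph{tangles} make the moments blow up, as Friedman observed for graphs \cite{Fr}. We remove them by M\"obius inversion, an idea used for surfaces in \cite{AM}, with a notion of tangle suited to polynomial lengths. Second, we need the probability that $X_n$ contains a given subsurface of size up to $n^{2/5}$. We start from the character expansion of \cite{MP,MNP,MPV}, and use centred edge variables as in \cite{Bor}. Third, there is no exact trace formula. Following \cite{HMN}, we use heat kernels and the Ancona--Gou\"ezel inequalities instead. Related sums over trivalent graphs appear in \cite{ES} in constant curvature, and for a single tripod in \cite{GL,LL}.

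The paper is organized as follows. In \S\ref{s2} we collect estimates on Green kernels, and in \S\ref{s3} the geometry of subsurfaces of covers. In \S\ref{s4} we state the main combinatorial estimate and deduce Theorem \ref{main} from it. That estimate is proved in \S\ref{s6}, using the embedding probabilities of \S\ref{s5}.

Constants $C,c>0$, and those implied by $\lesssim$, may change from line to line. They depend on $X$ and on the order $r$ of the moment considered, but never on $n$, which is assumed large.

\section{Heat kernels and Green kernels}\label{s2}

Fix $o\in\F$ and put $|u|=d(o,uo)$ for $u\in\Gamma$. For $\gamma\ne1$, let $\ell(\gamma)$ be its translation length, $\gamma_*$ its primitive root, and $\F_\gamma$ a fundamental domain for $\langle\gamma_*\rangle$. Let $F_n(\gamma)$ be the number of fixed points of $\phi_n(\gamma)$. Grouping the heat trace formula of \cite[\S2]{HMN} by conjugacy classes gives
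\begin{equation}\label{trace}
\sum_je^{-t\lambda_j(X_n)}=(n-1)\int_\F H(t,x,x)\dd x+\sum_{[\gamma]\ne1}(F_n(\gamma)-1)\int_{\F_\gamma}H(t,x,\gamma x)\dd x.
\end{equation}
For $0\le\lambda\le\lambda_0$ we set
\[
G_\lambda(x,y)=\int_0^\infty e^{\lambda t}H(t,x,y)\dd t,\qquad\bG_\lambda=\min(1,G_\lambda),\qquad G(u)=\bG_{\lambda_0}(o,uo).
\]
We quote the following facts from \cite[Theorems 1.1, 1.3--1.5, 1.7, Propositions 2.12, 2.16, 8.3, and \S3]{LL}.

\begin{thm}[Ledrappier--Lim]\label{LL}
Uniformly in $\lambda\in[0,\lambda_0]$:
\begin{enumerate}
\item $\bG_\lambda(x,y)\lesssim e^{Cd(y,z)}\bG_\lambda(x,z)$ and $\bG_\lambda(x,z)\bG_\lambda(z,y)\lesssim\bG_\lambda(x,y)$. The last inequality can be reversed when $z$ is at bounded distance from the geodesic $[x,y]$.
\item $\bG_\lambda(x,y)\lesssim e^{-cd(x,y)}$, and $\int_{S(x,R)}G_\lambda(x,y)^2\dd y\lesssim1$ for $R\ge1$.
\item The ratio $G_\lambda(x,y)G_\lambda(x',y')/\big(G_\lambda(x,y')G_\lambda(x',y)\big)$ tends to $1$ as the distance between $[x,x']$ and $[y,y']$ tends to infinity. Hence, as $\lambda\to\lambda_0$ and $y,y'$ tend to distinct points $\xi,\xi'\in\partial\wX$, there are positive continuous limits
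\[
\frac{G_\lambda(x,y)}{G_\lambda(o,y)}\to\kappa_\xi(x),\qquad\frac{G_\lambda(y,y')}{G_\lambda(y,o)G_\lambda(o,y')}\to\theta(\xi,\xi').
\]
\end{enumerate}
Moreover, $t^{3/2}e^{\lambda_0t}H(t,x,x)$ has a positive limit. Up to a scalar, there is a unique finite measure $\mu\neq0$ on $\partial\wX$ with $\mu(\gamma A)=\int_A\kappa_\xi(\gamma^{-1}o)^2\dd\mu(\xi)$ for all $\gamma$ and $A$. Normalize it by $\int_\F\int\kappa_\xi(x)^2\dd\mu\dd x=1$. Then
\begin{equation}\label{vertex}
\int\psi(\xi_1,\xi_2,\xi_3)\,\theta(\xi_1,\xi_2)\theta(\xi_2,\xi_3)\theta(\xi_3,\xi_1)\dd\mu^{\otimes3}=\beta^{-2}
\end{equation}
for any continuous, compactly supported $\psi\ge0$ on the space of distinct triples with $\sum_\gamma\psi\circ\gamma=1$.
\end{thm}

In the notation of \cite{LL}, $\beta=\sqrt\Upsilon$. Put $w(\gamma)=\bG_{\lambda_0}(x,\gamma x)$ for a point $x$ on the axis of $\gamma$. By (1), changing $x$ changes $w(\gamma)$ by a bounded factor. Parts (1) and (2) give, for $|t|\ge2$ and $l\ge0$,
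\begin{equation}\label{sums}
\begin{gathered}
w(u^t)\lesssim w(u)^2e^{-c(|t|-2)\ell(u)},\\
\sum_{l\le|u|<l+1}G(u)^2\lesssim1,\qquad\sum_{[u]:\ l\le\ell(u)<l+1}w(u)^2\lesssim\frac1{l+1}.
\end{gathered}
\end{equation}
For the last bound, a primitive class of length $l$ has $\gtrsim l$ elements whose axis meets $\F$, and the other classes contribute $O(e^{-cl})$.

\begin{lem}\label{decay}
For $\lambda=\lambda_0-\eta\in[0,\lambda_0)$, we have $\bG_\lambda(x,y)\lesssim\bG_{\lambda_0}(x,y)e^{-c\sqrt\eta\,d(x,y)}$ and
\begin{equation}\label{tailint}
\int_{\F_\gamma}G_\lambda(x,\gamma x)\dd x\lesssim\eta^{-1/2}\,\ell(\gamma_*)\,w(\gamma)\,e^{-c\sqrt\eta\,\ell(\gamma)}.
\end{equation}
\end{lem}

\begin{proof}
We have $\int G_\lambda(x,z)^2\dd z=\int te^{\lambda t}H(t,x,x)\dd t\asymp\eta^{-1/2}$, and the same estimate holds for $\bG_\lambda$. Let $d(x,y)\ge1$, let $x_i$ be the points of $[x,y]$ at integer distance from $x$, and let $z'$ be the projection of $z$ on $[x,y]$. By (1) and (2),
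\[
\bG_\lambda(x,z)\bG_\lambda(z,y)\asymp G_\lambda(x,y)\bG_\lambda(z',z)^2\gtrsim G_\lambda(x,y)\sum_i\bG_\lambda(x_i,z)^2.
\]
As $\partial_\lambda G_\lambda(x,y)=\int G_\lambda(x,z)G_\lambda(z,y)\dd z$, we get $\partial_\lambda\log G_\lambda(x,y)\gtrsim\eta^{-1/2}d(x,y)$. Integrating in $\lambda$ proves the first bound.

If $x'$ is the projection of $x$ on the axis of $\gamma$, then $[x,\gamma x]$ passes near $x'$ and $\gamma x'$. So $G_\lambda(x,\gamma x)\lesssim\bG_\lambda(x,x')^2\bG_\lambda(x',\gamma x')$, as in \cite[\S4]{HMN}. The points $x$ with $x'$ in a given unit segment contribute $O(\eta^{-1/2}w(\gamma)e^{-c\sqrt\eta\ell(\gamma)})$, which gives \eqref{tailint}.
\end{proof}

\begin{lem}\label{equi}
Let $\lambda=\lambda_0-\eta$ and $\lambda'=\lambda_0-\eta'$, with $\eta,\eta'\to0^+$. Then, weakly on $(\wX\cup\partial\wX)^2$,
\[
(\sqrt\eta+\sqrt{\eta'})\sum_{u\ne1}G_\lambda(o,uo)G_{\lambda'}(o,uo)\,\delta_{(uo,u^{-1}o)}\longrightarrow\beta\,\mu\otimes\mu.
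\]
\end{lem}

\begin{proof}
The masses are bounded by \eqref{sums} and Lemma \ref{decay}, and any limit point lives on $(\partial\wX)^2$. Replacing $u$ by $\gamma u$ moves $u^{-1}o$ by a bounded distance and, by (3), multiplies the weight asymptotically by $\kappa_\xi(\gamma^{-1}o)^2$. So the limit obeys the transformation rule of $\mu$ in the first variable, and by symmetry in the second. It is therefore $\beta'\mu\otimes\mu$ for some $\beta'\geq 0$.

Split the $y$-integral below over the translates $u\F$. By (3) and the normalization of $\mu$,
\[
(\sqrt\eta+\sqrt{\eta'})\int_\F\int_{\wX}G_\lambda(x,y)G_{\lambda'}(x,y)\dd y\dd x\to\beta'.
\]
The double integral equals $\int_0^\infty\frac{e^{\lambda t}-e^{\lambda't}}{\lambda-\lambda'}\int_\F H(t,x,x)\dd x\dd t$, which is equivalent to $\beta/(\sqrt\eta+\sqrt{\eta'})$ by \eqref{beta}. Hence $\beta'=\beta$.
\end{proof}

\section{Geometric preliminaries}\label{s3}

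\subsection{Complexes and hulls}
We use the standard presentation of $\Gamma$, with relator $\omega$ of length $p=4g$. It gives $X$ a cell structure with one vertex, $2g$ edges and one face. We take $o$ to be a vertex. Covers of $X$ may be infinite or disconnected. A path between vertices of a cover has a \emph{label} in $\Gamma$, which determines it up to homotopy once its origin is known.

We need two auxiliary metrics. In $d_h$, the face is the regular hyperbolic $p$-gon with angles $2\pi/p$, so that $X$ is hyperbolic. In $d_c$, it is the right-angled regular hyperbolic $p$-gon, so that $\wX$ is $\mathrm{CAT}(-1)$. In $\wX$, geodesics for $d$, $d_h$ and $d_c$ with the same endpoints stay at bounded distance from each other.

A \emph{complex} is a finite $2$-complex $Y$, equal to the union of its closed faces, with a locally injective cellular map to $X$. These are a variant of the tiled surfaces of \cite{MP}. We write $|Y|$ for the number of faces, and $\chi^-$ for the sum of $\max(-\chi,0)$ over components.

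There are $p$ possible corners at a vertex of $Y$. A \emph{gap} is a maximal run of missing corners, and $\bad(Y)$ is the number of gaps of length $1$ or $2$. We call $Y$ \emph{convex} if $\bad(Y)=0$, and use the same word for infinite unions of faces. A convex complex is locally convex for $d_c$. It therefore embeds as a deformation retract in a cover $\wY$ of $X$, and the universal cover of each component is $d_c$-convex in $\wX$ \cite[II.4.14]{BH}.

Every set of faces in a cover has a \emph{hull}, the smallest convex union of faces containing it. It is obtained by repeatedly filling gaps of length at most $2$, and its formation commutes with passing to the universal cover. The \emph{tube} $T(\sigma)$ of a $d_c$-geodesic $\sigma$ in $\wX$ is the union of the closed faces that meet $\sigma$. Tubes in other covers are images of these.

\begin{lem}\label{tube}
Tubes in $\wX$ are convex. Let $\sigma$ be a $d_c$-geodesic line and $I\subset\sigma$ a segment. Let $I'$ be $I$ shortened by a large constant at both ends. Let $E$ be a union of faces with no point projecting to $I$. Then the hull of $E$ has no point projecting to $I'$, and in the hull of $E\cup T(\sigma)$, every face with such a point belongs to $T(\sigma)$.
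\end{lem}

\begin{proof}
From a vertex outside a geodesic, any two points of the geodesic are seen at an angle less than $\pi$. So at most three faces at this vertex meet the geodesic. They are consecutive, because the union of all faces at a vertex is convex. Thus the gaps of a tube have length at least $p-3\ge5$.

On one side of $T(\sigma)$, choose boundary vertices $v,v'$ which project well inside the two components of $I\setminus I'$. From $v$, follow an edge that leaves at least three corners of the gap on the side of $v'$, and at least two on the other side. Continue with at least three corners on both sides at each later vertex. This is a geodesic ray whose projection on $T(\sigma)$ is $v$. Do the same at $v'$. The open region between the two rays and $T(\sigma)$ projects into $I$, and it contains all points outside $T(\sigma)$ on that side which project near $I'$.

Remove this region and the similar one on the other side. What remains is convex and contains $E\cup T(\sigma)$, which proves the last claim. It stays convex if we also remove the faces of $T(\sigma)$ that meet $\sigma$ only in a suitable bounded neighbourhood of $I'$. This proves the claim on the hull of $E$.
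\end{proof}

\begin{lem}\label{hull}
\begin{enumerate}
\item When the hull of $f$ faces is built by filling gaps one at a time, each intermediate complex satisfies $|Y|+8\chi(Y)+5\bad(Y)\le Cf$.
\item Up to isomorphism, there are at most $C^ff^{-\chi}$ connected complexes with $f$ faces and Euler characteristic $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\Psi=8\chi(Y)+\sum_{\text{gaps}}(7-\text{length})_+$. If $Y$ has $m_x$ gaps at the vertex $x$, then $\chi(Y)=\sum_x(1-m_x/2)-(p/2-1)|Y|$. Add a face one corner at a time. A corner changes the contribution of its vertex to $\Psi$ by $4-\alpha$. Here $\alpha\ge0$ if it creates a vertex or splits a gap, $\alpha\ge3$ if it shortens a gap, and $\alpha=6$ if it closes one. The whole face thus changes $\Psi$ by $8-\sum\alpha$.

We have $\sum\alpha\ge6$ for a face glued along an edge, $\sum\alpha\ge12$ for a face filling a gap of length $1$, and $\sum\alpha\ge9$ for a single face filling a gap of length $2$. So filling a gap of length at most $2$ never increases $\Psi+|Y|$.

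(2) Remove one face if $Y$ is closed. Then $Y$ collapses to a connected graph containing all its $v\le pf$ vertices, with at most $2-\chi$ independent cycles. There are at most $C^vv^{2-\chi}$ such labelled graphs. The graph and the set of base vertices of the faces determine $Y$, since a face with only one missing side determines that side.
\end{proof}

\subsection{Bands and tangles}
In this subsection we use $d_h$. A \emph{core} is a convex subsurface $K$ of finite area in a cover, which carries the fundamental group and is bounded by complete geodesics. It may have spikes. A \emph{branch point} of $K$ is a point with a lift lying within distance $1$ of all three sides of an ideal triangle contained in $\widetilde K$.

\begin{lem}\label{bands}
A core with $s$ spikes is the union of a \emph{thick part} and at most $3s-3\chi(K)$ disjoint \emph{bands}. A band is a finite or half-infinite strip of bounded width between two boundary geodesics, foliated by geodesic cross-arcs. The thick part is triangulated by $O(\mathrm{Area}\,K)$ triangles with bounded sides. It contains all branch points, and lies within bounded distance of them.
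\end{lem}

\begin{proof}
Apply the thick--thin decomposition \cite[Chapter 4]{Buser} to the double of $K$, with a small constant below the systole of $X$. The double has $s$ cusps and Euler characteristic $2\chi(K)-s$. Each short geodesic crosses $\partial K$, hence meets its mirror image, hence equals it. The bands are the halves of the collars and cusps.

The three sides of an ideal triangle cannot all run through one lifted band. So after shortening the bands by a constant, they contain no branch point. Conversely, any $x\in\widetilde K$ is within distance $1$ of a complete geodesic in $\widetilde K$, and every other ideal point of $\widetilde K$ projects on it to a branch point. If there is no branch point within distance $R$ of $x$, then two boundary geodesics pass within $O(e^{-R})$ of $x$. For $R$ large, $x$ is then in a band.
\end{proof}

\begin{defi}
Let $L=(\log n)^{1/4}$. A \emph{tangle} is a finitely generated non-cyclic subgroup $\Lambda<\Gamma$ such that every point of its convex core $K_\Lambda$ is within distance $L$ of a branch point. A cover is \emph{clean} if the fundamental groups of its components contain no tangle, and a convex complex $Y$ is clean if $\wY$ is. A complex $S$ is \emph{tangled} if there are maps $K_\Lambda\to S$ over $X$, from cores of tangles, whose images meet every face of $S$.
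\end{defi}

A union of tangled complexes is tangled. Suppose that $S$ is tangled and contained in a convex complex $Y$. The cores $K_\Lambda$ map into the convex core of $\wY$, and branch points map to branch points. If $K_\Lambda$ enters a band, it runs through all of it, so that band has length $O(L)$. Lemma \ref{bands} gives
\begin{equation}\label{dense}
|S|\lesssim L\,\chi^-(Y).
\end{equation}

\subsection{Green kernels on clean covers}
For vertices $x,y$ of a cover $X'$, let $G_{X'}(x,y)=\sum_uG(u)$, the sum being over the labels of paths from $x$ to $y$.

\begin{propo}\label{green}
Let $X'$ be a clean cover of finite type with $\chi^-(X')\le k\le n$, and let $A$ be a set of at most $k$ vertices. The matrix $G_{X'}$ has norm at most $C\log^C(k+2)$ on $\ell^2(A)$.
\end{propo}

\begin{proof}
Suppose first that all components have trivial or cyclic fundamental group, and that $|A|\le Ck$. Take $R=C\log(k+2)$. A coset of a cyclic group has $O(t)$ elements with $|u|\le t$, so labels with $|u|>R$ contribute $O(e^{-cR})$ to each entry, and $O(1)$ to the norm. By amenability of cyclic groups, the other labels contribute at most the norm of $G\mathbf 1_{|u|\le R}$ in the regular representation. This is at most $CR^C$, by \eqref{sums} and the rapid decay property \cite{Jol}. Call the resulting bound $M_0$.

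In general, let $K$ be the union of the convex cores of the components with $\chi<0$. Let $l=C_1\log\log(k+10)$, with $C_1$ large. Cut $K$ along the middle arc of each band longer than $l$. Let $X''$ be the union of the covers associated with the pieces, and of the components with $\chi\geq 0$. It is clean.

We claim that $\chi^-(X'')\le\chi^-(X')/2$. The convex core of $X''$ has boundary length $O(l\chi^-(X'))$, by Lemma \ref{bands}. On the other hand, a clean core with $\chi<0$ has a band of length at least $L$. Cutting it lowers $\chi^-$ by one and the boundary length by at least $L/2$. By induction, the boundary length is at least $L\chi^-(X'')/2$. Since $l=o(L)$, the claim follows.

Given a path, project its endpoints to $K$ and straighten it. Call it \emph{cheap} if the result crosses none of the halves of the cut bands completely. A cheap path that meets no middle arc lifts to $X''$. A cheap path that meets one stays in that band, and lifts to a copy of $\wX$ assigned to the band. Hence the matrix $G^{\rm ch}$ of cheap paths has norm at most $M''+M_0$, where $M''$ is the norm for $X''$ on a set of the same size.

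For each half-band, choose two vertices near its two ends which project to its interior. Add these $O(\chi^-(X'))$ vertices to $A$. Cut an arbitrary path at the chosen vertices of each half-band that it crosses. The intermediate pieces are cheap, so Theorem \ref{LL}(1),(2) give, entrywise,
\[
G_{X'}\le\sum_{m\ge0}G^{\rm ch}\big(Ce^{-cl}J\,G^{\rm ch}\big)^m,
\]
where $J$ exchanges the two vertices of each half-band. The norm for $X'$ is therefore at most $(M''+M_0)/(1-Ce^{-cl}(M''+M_0))$, whenever the denominator is positive.

We iterate, with the same $l$. After $t\le\log_2k+1$ rounds we reach $\chi^-=0$, and $A$ never has more than $Ck$ elements. For $C_1$ large, $e^{-cl}t^2M_0$ is small, and the recursion gives the bound $2(t+1)M_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Strategy of the proof}
Put $q=(\beta n)^{1/3}$ and $a_j=q^2(\lambda_0-\lambda_j(X_n))$. For $\varphi\in C_c(0,\infty)$, let
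\[
Z(\varphi)=\int\varphi(\tau)\sum_je^{\tau a_j}\dd\tau,\qquad I(\varphi)=\int\frac{\varphi(\tau)}{2\sqrt\pi\,\tau^{3/2}}\dd\tau.
\]
We compute the joint moments of the $Z(\varphi)$ on an event of high probability, and compare them with those of the GOE.

Let $R=q\log n$. Let $\chi_R$ be a smooth cutoff with values in $[0,1]$ and uniformly bounded derivatives, equal to $1$ on $[0,R]$ and to $0$ beyond $R+1$. Let $Z^\flat(\varphi)$ be obtained by inserting $\chi_R(d(x,\gamma x))$ in \eqref{trace}. By \eqref{beta},
\begin{equation}\label{Zflat}
Z^\flat(\varphi)=I(\varphi)+o(1)+\sum_{[\gamma]\ne1}\nu_\gamma(\varphi)\,(F_n(\gamma)-1).
\end{equation}
Here the $o(1)$ is deterministic, and $\nu_\gamma$ is the measure with density
\[
e^{\lambda_0\tau q^2}\int_{\F_\gamma}H(\tau q^2,x,\gamma x)\,\chi_R(d(x,\gamma x))\dd x.
\]
By \eqref{tailint} with $\eta=s^2/q^2$, we have $\int e^{-s^2\tau}\dd\nu_\gamma\lesssim\frac{\ell(\gamma_*)}{sq}w(\gamma)e^{-cs\ell(\gamma)/q}$. Optimizing in $s\ge1$ gives, with constants depending on $\varphi$,
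\begin{equation}\label{nubound}
|\nu_\gamma(\varphi)|\lesssim\frac{\ell(\gamma_*)}q\,w(\gamma)\,e^{-c(\ell(\gamma)/q)^2}.
\end{equation}

\subsection{The main combinatorial estimate}
Let $\bg=(\gamma_1,\dots,\gamma_r)$ be a tuple of nontrivial conjugacy classes, represented by fixed parametrized closed geodesics. A \emph{configuration} is a cover of $X$ with a closed lift of each $\gamma_i$, such that every component contains a lift. It is \emph{generic} if each component is of one of two kinds:
\begin{itemize}
\item an annulus whose closed geodesic has length at least $n^{1/4}$ and is run through exactly twice by the lifts;
\item a surface with $\chi<0$ whose convex core has $-3\chi$ bands, each of length at least $n^{1/4}$ and crossed exactly twice by the lifts.
\end{itemize}
In the second case, the components of the thick part are discs, each adjacent to three band ends. Let $N_k(\bg)$ be the number of isomorphism classes of generic configurations with Euler characteristic $-k$. For a function $A$ of $\bg$, put
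\[
\|A\|_x=\sum_{\bg:\ \max\ell(\gamma_i)\le xq}|A(\bg)|\prod_{i=1}^r\frac{\ell(\gamma_{i*})}q\,w(\gamma_i).
\]

\begin{thm}\label{comb}
There are events $\G_n$ with $\pp(\G_n)\to1$ such that, for each fixed $r$ and all $\bg$ with $\max\ell(\gamma_i)\le q\log^2n$,
\[
\E\Big[\mathbf 1_{\G_n}\prod_{i=1}^r(F_n(\gamma_i)-1)\Big]=\sum_{k\ge0}A_k(\bg)+O\big(\exp(-n^{0.34})\big),
\]
where the following holds for $1\le x\le\log^2n$.
\begin{enumerate}
\item $\|A_k\|_x\le(Cx)^{3k+r}(k+1)^{-9k/5}$ if $k\le n^{1/10}$, and $\|A_k\|_x\le n^{-k/11}$ otherwise. In particular, $\sum_k\|A_k\|_x\le\exp(Cx^{5/3})$.
\item For fixed $k$, we have $\|A_k-n^{-k}N_k\|_x=O_k(n^{-c})$.
\end{enumerate}
\end{thm}

The error term stays negligible after summing over the $\exp(O(q\log^2n))$ tuples. We now prove Theorem \ref{main}, assuming Theorem \ref{comb}.

\subsection{The contribution of long geodesics}

\begin{propo}\label{trunc}
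There are events $\G_n'\subset\G_n$ with $\pp(\G_n')\to1$ on which $Z(\varphi)-Z^\flat(\varphi)\to0$ uniformly, for each $\varphi$.
\end{propo}

\begin{proof}
By a diagonal argument, we may assume that $\varphi$ is supported in a fixed interval $(0,T]$. We let $\Gamma$-invariant kernels act on the new part of $L^2(X_n)$, and write $\|\cdot\|_2$ for the Hilbert--Schmidt norm there.

Suppose that $|B(x,y)|\le\bG_{\lambda_0}(x,y)\mathbf 1_{d(x,y)\le R+1}$. By Theorem \ref{LL}(1),(2), $|BB^*(x,y)|\lesssim R^2\bG_{\lambda_0}(x,y)$. In the trace formula for $BB^*$, the coefficient of $F_n(\gamma)-1$ is then $O(R^3\ell(\gamma_*)w(\gamma))$, as in the proof of \eqref{tailint}. It vanishes for $\ell(\gamma)>2R+2$. Theorem \ref{comb} with $r=1$ gives
\begin{equation}\label{HS}
\E\big[\mathbf 1_{\G_n}\|B\|_2^2\big]\le\exp\big(C(\log n)^{5/3}\big).
\end{equation}

Let $U(t)=e^{-t(\Delta-\lambda_0)}$, let $K(t)$ have kernel $e^{\lambda_0t}H(t,x,y)\chi_R(d(x,y))$, and let $E(t)=(\partial_t+\Delta-\lambda_0)K(t)$. The kernel of $E(t)$ is supported in $R\le d(x,y)\le R+1$. For $d(x,y)\ge1$, interior parabolic estimates and the Harnack inequality give
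\[
e^{\lambda_0t}(H+|\nabla H|)(t,x,y)\lesssim e^{\lambda_0t}\int_{t+1}^{t+2}H(t',x,y)\dd t'\lesssim e^{\eta t}G_{\lambda_0-\eta}(x,y).
\]
Take $\sqrt\eta$ to be a small multiple of $(\log n)/(Tq)$. By Lemma \ref{decay}, the kernel of $E(t)$ is $O(e^{-c\log^2n}\bG_{\lambda_0})$ for $t\le Tq^2$. Also, the kernel of $K(t)$ is $O(\bG_{\lambda_0})$ for $t\ge1$, and $\|K(t)\|_2^2\lesssim n/t$ for $t\le1$. By \eqref{HS} and Markov's inequality, with probability tending to $1$,
\[
\int_0^{Tq^2}\|K\|_2\le\exp\big(C(\log n)^{5/3}\big),\qquad\int_0^{Tq^2}\|E\|_2\le e^{-c\log^2n}.
\]
Duhamel's formula $K(t)-U(t)=\int_0^tU(t-t')E(t')\dd t'$ now gives $\int\|U\|_2\le2\int\|K\|_2$, and then $\int|\Tr K-\Tr U|\le\int\|U\|_2\int\|E\|_2=o(1)$.
\end{proof}

\subsection{The contribution of generic configurations}
A \emph{diagram} $\D$ is a finite graph with $r$ numbered leaves and all other vertices trivalent, together with $r$ closed paths. The $i$-th path starts and ends at the $i$-th leaf and does not backtrack in between, and every edge is traversed exactly twice in total. If $\chi(\D)=-k$, there are $2k+r$ trivalent vertices and $3k+2r$ edges. Each of the three turns at a trivalent vertex is taken exactly once.

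Given $s_1,\dots,s_r>0$, let $s_e,s_e'$ be the variables of the two paths through the edge $e$, and put
\[
W_k(s)=\sum_{\chi(\D)=-k}\ \prod_e\frac1{s_e+s_e'}.
\]

\begin{propo}\label{generic}
For fixed $k$ and $s$,
\[
n^{-k}\sum_{\bg}N_k(\bg)\prod_i\int e^{-s_i^2\tau}\dd\nu_{\gamma_i}(\tau)\longrightarrow W_k(s).
\]
\end{propo}

\begin{proof}
Put $\lambda^i=\lambda_0-s_i^2/q^2$, and unfold each $\F_{\gamma_i}$. The left-hand side becomes a sum over elements $\gamma_i\in\Gamma$, and over generic covers with vertices $y_i$ at which $\gamma_i$ lifts to a loop, of
\begin{equation}\label{summand}
\beta^kq^{-3k-2r}\prod_i\int_\F G_{\lambda^i}(x,\gamma_ix)\chi_R(d(x,\gamma_ix))\dd x.
\end{equation}
Join $y_i$ to the corresponding closed geodesic by a perpendicular segment, its \emph{tail}. Discard the terms in which a tail is shorter than $n^{1/5}$, or has its foot within $n^{1/5}$ of the thick part or of another foot. Each foot runs over a closed geodesic of length $\gtrsim n^{1/4}$. So in the proof of \eqref{tailint}, the discarded terms gain a factor $O_k(n^{-1/20})$. Their sum is $o(1)$ by Theorem \ref{comb}.

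Each remaining term determines a diagram, whose leaves are the $y_i$ and whose trivalent vertices are the feet and the thick discs. Choosing a vertex of the cover near each trivalent vertex gives labels $u_e\in\Gamma$ on the oriented edges. The element $\gamma_i$ is the product of the labels along the $i$-th path. Other choices change the labels by the free action of one copy of $\Gamma$ at each trivalent vertex.

Extend $\psi$ from \eqref{vertex} continuously to a small neighbourhood of its support in $(\wX\cup\partial\wX)^3$. Weight a labelling by the product, over the trivalent vertices, of $\psi$ evaluated at the three outgoing points $u_e^{\pm1}o$. Only boundedly many choices have nonzero weight, and since $\sum\psi\circ\gamma=1$, their weights add up to $1+o(1)$. Conversely, take a labelling with nonzero weight and all $|u_e|\ge n^{0.3}$. It maps reduced paths of $\D$ to uniform quasi-geodesics, so it comes from exactly one of the remaining terms.

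By Theorem \ref{LL}(1) and Lemma \ref{decay}, \eqref{summand} is $O_{k,s}\big(\prod_eq^{-1}G(u_e)^2e^{-c|u_e|/q}\big)$. By \eqref{sums}, labellings with some $|u_e|\notin[n^{0.3},q\sqrt{\log n}]$ are negligible. For the others, $\chi_R=1$. Applying Theorem \ref{LL}(3) at the successive turns of the $i$-th path gives
\[
G_{\lambda^i}(x,\gamma_ix)=(1+o(1))\,\kappa_{\xi_i}(x)^2\prod_{\text{steps}}G_{\lambda^i}(o,u_eo)\prod_{\text{turns}}\theta(\xi,\xi').
\]
Here $\xi_i$ is the direction of the edge at the leaf, and $\xi,\xi'$ are the two outgoing directions at a turn.

We now sum each $u_e$ using Lemma \ref{equi}. An edge contributes $\beta q/(s_e+s_e')$, a leaf contributes $1$, and a trivalent vertex contributes $\beta^{-2}$ by \eqref{vertex}. The powers of $q$ cancel, and the power of $\beta$ is $k+(3k+2r)-2(2k+r)=0$.
\end{proof}

By the continuity theorem, $W_k$ is the Laplace transform in $(s_1^2,\dots,s_r^2)$ of a positive measure $\mathfrak w_k$, and $n^{-k}\sum_{\bg}N_k(\bg)\bigotimes_i\nu_{\gamma_i}\to\mathfrak w_k$ vaguely. The Gaussian factor in \eqref{nubound} dominates the bound $\exp(Cx^{5/3})$ of Theorem \ref{comb}. So dominated convergence in \eqref{Zflat} gives
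\begin{equation}\label{moments}
\E\Big[\mathbf 1_{\G_n}\prod_{i=1}^r\big(Z^\flat(\varphi_i)-I(\varphi_i)\big)\Big]\longrightarrow\sum_{k\ge0}\mathfrak w_k(\varphi_1\otimes\dots\otimes\varphi_r)<\infty.
\end{equation}

\subsection{Comparison with the GOE}
The right-hand side of \eqref{moments} is also the corresponding moment for the Airy$_1$ process. This is a form of the expansions in \cite{Ok,FS,Sodin}, and we recall the argument to fix the normalization.

Let $A$ be an $N\times N$ GOE matrix, and for this computation put $q=N^{1/3}$. The joint moments of the variables
\[
\frac1{2q^2}\sum_m\varphi\Big(\frac m{2q^2}\Big)\Tr(A/2)^m
\]
converge to those of $\int\varphi(\tau)\sum_je^{\tau\mathfrak a_j}\dd\tau$, see \cite{Sosh}. The left edge of the spectrum cancels between consecutive values of $m$.

By Wick's formula, $\E\prod_i\Tr A^{m_i}$ is a sum over the gluings of the sides of $r$ rooted polygons, with both orientations allowed. A gluing has weight $N^{-k}$, where $-k$ is the Euler characteristic of the resulting graph. A polygon that folds to a tree gives a Catalan number, which tends to the term $I(\varphi)$. We subtract these terms. In any other gluing, prune all leaves except the roots and suppress the other vertices of degree two. The resulting shape has at most $3k+2r$ edges, with equality exactly for diagrams.

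Write $z_i=2e^{s_i^2/2q^2}=y_i+y_i^{-1}$ with $y_i<1$, so that $y_i=1-s_i/q+O(s_i^2/q^2)$. Summing over the pruned trees and the edge lengths, a shape contributes to the Laplace transform the amount
\[
N^{-k}\prod_i\frac{z_iy_i}{2q^2}\prod_e\frac{y_ey_e'}{1-y_ey_e'}.
\]
This tends to $\prod_e(s_e+s_e')^{-1}$ for diagrams, and to $0$ otherwise. There are at most $(C(k+1))^{k+r}$ shapes for each $k$, and only $k\lesssim q^2$ occurs. Taking $s_i=\sqrt{k+1}$ bounds their total contribution to a fixed test function by $C^{k+1}(k+1)^{-k/2}$. So we may sum over $k$, and we obtain the right-hand side of \eqref{moments}.

\begin{proof}[End of the proof of Theorem \ref{main}]
By \eqref{moments}, $\mathbf 1_{\G_n}Z^\flat(\varphi)$ is bounded in every $L^r$. Proposition \ref{trunc} then shows that
\[
\E\Big[\mathbf 1_{\G'_n}\prod_i\sum_j\widehat\varphi_i(a_j)\Big]\longrightarrow\E\Big[\prod_i\sum_j\widehat\varphi_i(\mathfrak a_j)\Big],\qquad\widehat\varphi(a)=\int\varphi(\tau)e^{\tau a}\dd\tau.
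\]
Each $\widehat\varphi$ is $o(\widehat\varphi_-+\widehat\varphi_+)$ at $\pm\infty$, if $\varphi_\pm\ge0$ are nonzero and supported on either side of the support of $\varphi$. So the $r$-th moment measures of $\sum_j\delta_{a_j}$ on $\G_n'$ are locally bounded, with uniformly small tails. Any vague limit has the same Laplace transform on $(0,\infty)^r$ as the $r$-th moment measure of the Airy$_1$ process, and hence equals it.

Thus the joint moments of the numbers of points in half-lines $(a,\infty)$ converge. For the Airy$_1$ process these moments determine the law \cite{Sosh}. Since $\pp(\G_n')\to1$, the theorem follows.
\end{proof}

\section{Embeddings of complexes in random covers}\label{s5}

Let $Q=n^{2/5}$, and let $\emb(Y)$ be the number of embeddings $Y\to X_n$ over $X$. A function of $Y$ has \emph{degree at most $J$} if it is a linear combination of functions $Y\mapsto\#\{\text{maps }Y'\to Y\text{ over }X\}$, where each $Y'$ is a union of at most $J$ closed cells. The coefficients may depend on $n$. Degrees add under multiplication.

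\begin{propo}\label{embed}
For complexes $Y$ with at most $Q$ vertices, we have $\E\emb(Y)\lesssim n^{\chi(Y)+\bad(Y)/5}$. Moreover, for each integer $0\le J\le Q$, there is a function $P_J$ of degree at most $J$, with $P_0=1$, such that for all such $Y$ that are convex,
\[
\big|n^{-\chi(Y)}\E\emb(Y)-P_J(Y)\big|\lesssim n^{-c(J+1)}.
\]
\end{propo}

\subsection{The character expansion}
Let $Y$ have $v$ vertices, $f$ faces, and $e_a$ edges over the generator $a$. Identify its vertices with points of $[n]=\{1,\dots,n\}$. Let $\E_Y$ denote expectation over independent uniform permutations, one for each generator, that extend the edges of $Y$.

Put $N=n-f$. For $0\le j\le p$, let $\Omega_j$ be the complement in $[n]$ of the $j$-th corners of the faces of $Y$, so that $\Omega_p=\Omega_0$. The $j$-th letter of $\omega$ induces a bijection $\sigma_j:\Omega_{j-1}\to\Omega_j$, and $\omega$ acts on $\Omega_0$ as an even permutation.

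Write $d_\rho$ and $\ch_\rho$ for the dimension and character of a partition $\rho$. By Frobenius' formula, $|\mathrm{Hom}(\Gamma,\mathcal S_n)|=(n!)^{2g-1}\zeta_n$ with $\zeta_n=\sum_{\rho\vdash n}d_\rho^{2-2g}$. By \cite{LS}, $\sum_{\rho\vdash n}d_\rho^{-t}=2+O(n^{-t})$ for each $t>0$. Expanding the indicator of $\omega=1$ in characters of $\mathcal S_N$ gives
\begin{equation}\label{Xi}
\E\emb(Y)=\frac{(n)_v(n)_f}{\prod_a(n)_{e_a}}\cdot\frac\Xi{\zeta_n},\qquad\Xi=\sum_{\rho\vdash N}d_\rho\,\E_Y\ch_\rho(\omega),
\end{equation}
where $(n)_v=n(n-1)\cdots(n-v+1)$. The first factor is $n^{\chi(Y)}(1+O(Q^2/n))$. Let $\Xi_b$ be the part of $\Xi$ with $\rho_1=N-b$. In particular, $\Xi_0=1$.

\begin{lem}\label{large}
For $B=\lceil C_2Q\rceil$ with $C_2$ large, $\Xi=2\sum_{b\le B}\Xi_b+O(n^{-Q})$.
\end{lem}

\begin{proof}
Transposed partitions contribute equally. It remains to bound the terms with more than $B$ boxes outside the first row and more than $B$ outside the first column. We may assume $\rho_1\ge\sqrt N$. Keeping the first row and $B$ other boxes, the branching rule gives $d_\rho\ge\binom{\rho_1}B\ge n^{B/11}$.

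Let $\mathcal H$ be the symmetric group on the points outside $Y$. Its index in $\mathcal S_N$ is $m\le n^Q$. The law of each generator is invariant under multiplication by $\mathcal H$. After conditioning, $\omega$ is therefore a product of $g$ independent factors $hAh'A'h^{-1}A''h'^{-1}A'''$, with $h,h'$ uniform in $\mathcal H$ and the other permutations fixed.

By Frobenius reciprocity, $\rho|_{\mathcal H}$ has at most $m$ irreducible summands, each of dimension at least $d_\rho/m$. By Schur orthogonality, $\E[\rho(h)\otimes\rho(h^{-1})]$ is the flip of the two factors times a sum of at most $m^2$ terms $d^{-1}U\otimes U^*$. Here $U$ is a partial isometry between two summands of dimension $d$. Applying this to $h$ and then to $h'$, the mean of each factor is a sum of at most $m^4$ operators of norm at most $(m/d_\rho)^2$. Hence $|d_\rho\E_Y\ch_\rho(\omega)|\le m^{6g}d_\rho^{2-2g}$. The sum of these terms is $\lesssim n^{6gQ-B/11}\sum_\rho d_\rho^{-1}$.
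\end{proof}

\subsection{The contribution of small representations}

\begin{lem}\label{small}
For $1\le b\le B$, we have $|\Xi_b|\le C^bn^{(\bad(Y)-b)/5}$.
\end{lem}

\begin{proof}
\emph{Step 1: centring.} Consider functions on injective $b$-tuples in $\Omega_0$. By Young's rule, $\rho=(N-b,\bar\rho)$ occurs in this space with multiplicity $d_{\bar\rho}$, and does not occur for $(b-1)$-tuples. Let $\Pi_\rho$ be the isotypic projection, and $\Theta=\sum_\rho(d_\rho/d_{\bar\rho})\Pi_\rho$. Then $\Xi_b=\E_Y\Tr(\Theta\,\omega^{\otimes b})$ and $\|\Theta\|\le\binom Nb\le n^b$.

Functions in the range of $\Theta$ have zero sum in each coordinate, and this property is preserved by each $\sigma_j$. We may therefore subtract $1/N$ from every matrix entry of $\sigma_j$:
\begin{equation}\label{strands}
\Xi_b=\sum_{I_0,\dots,I_p}\Theta(I_p,I_0)\,\E_Y\prod_{j=1}^p\prod_{i=1}^b\Big(\mathbf 1_{\sigma_j(I_{j-1}(i))=I_j(i)}-\frac1N\Big),
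\end{equation}
where $I_j$ runs over injective $b$-tuples in $\Omega_j$.

Let $t=|I_p\setminus I_0|$, the tuples being viewed as sets. Use the zero-sum relation in a coordinate of $I_p$ whose value is not in $I_0$. By equivariance, at least $N-2b$ of its terms are equal, and the other $t$ terms have parameter $t-1$. By induction, $|\Theta(I_p,I_0)|\le n^b(CQ/n)^t$.

\emph{Step 2: the expectation.} A term of \eqref{strands} consists of $b$ strands, each making $p$ steps along potential edges. Let $v'$ and $e'$ be the numbers of distinct vertices and edges used that are not in $Y$. Each generator occurs twice in $\omega$ and the $I_j$ are injective, so a half-edge is used by at most two steps. Call an edge \emph{isolated} if its two half-edges are absent from $Y$ and are each used by one step only. Let $e_1$ be the number of isolated edges. We claim that the expectation is at most
\begin{equation}\label{centred}
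C^bn^{-e'}(Q/n)^{e_1/2}
\end{equation}
in absolute value.

Expand the factors of the other edges outside $Y$, and condition on the indicators that appear. This yields $C^bn^{-(e'-e_1)}$ times a product over the generators. A generator with $m\geq 1$ isolated edges contributes
\[
N^{-m}\sum_{i=0}^m(-1)^{m-i}\binom mih(i),\qquad h(z)=N^z\frac{\Gamma(n'-z+1)}{\Gamma(n'+1)},
\]
for some $n'=n-O(Q)$. The sum equals $\frac{m!}{2\pi i}\oint\frac{h(z)\,\mathrm dz}{z(z-1)\cdots(z-m)}$. On the circle $|z|=m\sqrt{n/Q}$, we have $|\log h(z)|\lesssim|z|(Q+|z|)/n\lesssim m$. So the sum is at most $(C\sqrt{Q/n})^m$, and \eqref{centred} follows.

\emph{Step 3: counting.} Reveal the strands one at a time. A starting point is either fresh or one of $O(Q)$ known vertices. A step follows one of at most two known edges, or goes to a fresh vertex, or takes a new edge to one of $O(Q)$ known vertices. For given $v',e'$, there are thus at most $C^bQ^{b+e'-v'}n^{v'}$ terms. Therefore
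\begin{equation}\label{Texp}
|\Xi_b|\le(CnQ)^b(Q/n)^{\min T},\qquad T=e'-v'+e_1/2+t.
\end{equation}

\emph{Step 4: a lower bound for $T$.} Around each point of $[n]$, arrange $2p$ slots in a circle, two in each corner and two along each half-edge. Each of the $2pb$ ends of steps occupies one slot. The two slots of a corner are occupied together, except for the base corner at the $2t$ points of $I_0\triangle I_p$. The corners of $Y$ are never occupied.

Give each occupied slot the value $1/4$. At each end of a maximal run of occupied slots, add $-1/4$ if the run stops at an edge of $Y$, and $1/2$ otherwise. Runs that stop in the middle of a base corner receive $t$ in total. Apart from this, an edge of $Y$ receives $0$, an isolated edge $3/2$, and any other edge at most $1$. So $T$ is at least the total value minus $v'$.

At a vertex outside $Y$, the value minus $1$ is $p/2-1\ge2p/6$ if all slots are occupied, and is otherwise at least a quarter of the number of occupied slots. At a vertex of $Y$, a run has value at least a quarter of its length, unless it fills a gap. A filled gap with $m$ corners has value $(m-1)/2$. This is at least $2m/6$ if $m\ge3$, and at least $2m/6-1/3$ otherwise. Hence $T\ge(pb-\bad(Y))/3$. Since $p\ge8$ and $Q=n^{2/5}$, the lemma follows from \eqref{Texp}.
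\end{proof}

\begin{proof}[Proof of Proposition \ref{embed}]
The first bound, and the case of bounded $J$ with $P_J=1$, follow from \eqref{Xi} and the two lemmas. For large $J$, fix a small $\varepsilon>0$. When $Y$ is convex, the terms with $b>\varepsilon J$ contribute $O(n^{-\varepsilon J/6})$.

Let $b\le\varepsilon J$. By the Jacobi--Trudi formula, $\ch_\rho(\omega)$ is a signed sum of at most $(b+1)!$ terms. Each counts tuples of disjoint $\omega$-invariant subsets of $\Omega_0$, of prescribed sizes adding up to at most $b$. Also, $d_\rho$ is a polynomial in $N$.

Sort these tuples by the graph traced by their trajectories, which has at most $pb$ edges, and by the part of this graph that lies in $Y$. Each of the $n^{O(b)}$ types contributes a factor $(n-v)_{v'}/\prod_a(n-e_a)_{e'_a}$, times the number of injections of that part in $Y$ for which certain adjacent cells are absent. By inclusion--exclusion, this number is a function of degree $O(b)$. It is at most $n^{O(b)}$.

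Now multiply by $n^{-\chi(Y)}$ times the first factor of \eqref{Xi}, written with Gamma functions. The coefficients are then holomorphic functions of $(v,(e_a),f)$, bounded by $n^{O(b)}$ on the polydisc of radius $\sqrt n$. Replace them by their Taylor polynomials of degree $\lfloor J/2\rfloor$. The error is at most $n^{O(\varepsilon J)}(CQ/\sqrt n)^{J/2}$. As $v$, $e_a$ and $f$ have degree $1$, the result has degree at most $J$ if $\varepsilon$ is small.
\end{proof}

\section{Proof of the main combinatorial estimate}\label{s6}

\subsection{Removing tangles}

\begin{lem}\label{explode}
Let $n^{0.34}\le f\le n^{0.36}$. With probability at least $1-n^{-f}$, every set of at most $f$ faces of $X_n$ has a hull with at most $C_0f$ faces.
\end{lem}

\begin{proof}
Otherwise, by Lemma \ref{hull}(1), $X_n$ contains a complex $Y$ with at most $f$ components, $C_0f<|Y|\le C_0f+2$, and $\chi(Y)+\bad(Y)/3\le-(C_0-C)f/8$. By Lemma \ref{hull}(2) and Proposition \ref{embed}, the expected number of these is at most $C^{C_0f}Q^f(n/Q)^{-(C_0-C)f/8}$. This is less than $n^{-f}$ for $C_0$ large.
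\end{proof}

Let $f_0=n^{0.35}$, and let $\G_n$ be the event that $X_n$ contains no nonempty tangled complex with at most $f_0$ faces. For a complex $S$, put
\[
\mathrm m(S)=\sum_{S'\subset S}(-1)^{|S|-|S'|}\mathbf 1\{S'\text{ contains no nonempty tangled complex}\},
\]
where $S'$ runs over sets of faces. Then $|\mathrm m(S)|\le2^{|S|}$. Moreover, $\mathrm m(S)=0$ unless $S$ is tangled, since a face lying in no tangled subcomplex pairs off the terms. Set
\[
W=\sum_{S\subset X_n,\ |S|\le f_0}\mathrm m(S).
\]

\begin{lem}\label{mobius}
We have $\pp(\G_n)\to1$ and $\E|W-\mathbf 1_{\G_n}|\le n^{-cf_0/L}$.
\end{lem}

\begin{proof}
Let $S\subset X_n$ be tangled with $1\le|S|=f\le2f_0$. Outside the exceptional event of Lemma \ref{explode} at scale $n^{0.36}$, its hull $Y$ has at most $Q$ vertices. Every component of $Y$ has $\chi<0$. With $k=-\chi(Y)$, we have $f\lesssim Lk$ by \eqref{dense}, and $|Y|\lesssim Lk$ by Lemma \ref{hull}(1). So the expected number of such $S$ is at most
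\begin{equation}\label{rare}
\sum_{k\ge\max(1,cf/L)}C^{Lk}(Q/n)^k+n^{f-n^{0.36}}\le n^{-c(1+f/L)}.
\end{equation}
Summing over $f$ gives $\pp(\G_n)\to1$. Grouping the pairs $S,S'$ in $W^2$ by their union gives $\E W^2\le1+\sum_f12^fn^{-c(1+f/L)}\le2$.

Let $U$ be the union of all tangled complexes in $X_n$ with at most $f_0$ faces. If $|U|\le f_0$, then $W=\mathbf 1_{\G_n}$ by M\"obius inversion. Otherwise $X_n$ contains a tangled complex with between $f_0$ and $2f_0$ faces. We conclude by \eqref{rare} and Cauchy--Schwarz.
\end{proof}

\subsection{Patterns}
Let $D=(\log n)^{1/2}$, so that $L=o(D)$ and $e^{CD}=n^{o(1)}$. Represent each $\gamma_i$ by its closed $d_c$-geodesic. Place \emph{sites} on it, equally spaced with spacing in $[D,2D]$. If its length is less than $D$, place a single site and call the curve \emph{short}.

Cutting a curve at $m\ge1$ sites gives $m$ arcs, which have $n^m$ lifts to $X_n$ in all. The uncut curve has $F_n(\gamma_i)$ closed lifts. Therefore
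\begin{equation}\label{cuts}
\prod_i(F_n(\gamma_i)-1)=\sum_{\mathcal C}(-1/n)^{|\mathcal C|}\,\#\{\text{lifts of the curves cut at }\mathcal C\},
\end{equation}
where $\mathcal C$ runs over all sets of sites. Call a lift clean if the hull of its tubes is clean, and let $\mathcal T$ be the right-hand side of \eqref{cuts} restricted to clean lifts. Both sides of \eqref{cuts}, and $\mathcal T$, are at most $\exp(n^{0.335})$ in absolute value.

On $\G_n$, and outside the exceptional event of Lemma \ref{explode} at scale $n^{0.34}$, every lift is clean. Indeed, a tangle would give a tangled complex within bounded distance of the hull, with $O(n^{0.34})$ faces. By Lemma \ref{mobius}, the expectation in Theorem \ref{comb} equals $\E[W\mathcal T]$ up to $O(\exp(-n^{0.34}))$.

A \emph{pattern} consists of a set of cuts $\mathcal C$, a convex complex $Y$, a clean lift to $Y$ of the cut curves and their tubes, and a tangled $S\subset Y$ with $|S|\le f_0$, possibly empty. We require that $Y$ be the hull of $S$ and the tubes. Its \emph{excess} is $k=|\mathcal C|-\chi(Y)$. Summing over isomorphism classes,
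\begin{equation}\label{patterns}
\E[W\mathcal T]=\sum_{\text{patterns}}\frac{\mathrm m(S)}{|\mathrm{Aut}|}\,(-1/n)^{|\mathcal C|}\,\E\emb(Y).
\end{equation}
Patterns with $k>n^{0.37}$ occur only on the exceptional event of Lemma \ref{explode} at scale $n^{0.36}$. They contribute at most $\exp(n^{0.335})(2n)^{f_0+1}n^{-n^{0.36}}$, and we discard them. The other patterns have at most $Q$ vertices, by Lemma \ref{hull}(1). We define $A_k(\bg)$ to be the part of \eqref{patterns} with excess $k$, for $k\le n^{0.37}$, and $0$ for larger $k$.

\subsection{Cancellations}
For a site $t$ on a curve that is not short, let $I_t\supset I_t'$ be the intervals of radii $D/3$ and $D/4$ around $t$. If $t$ is cut, each consists of two halves, whose tubes we regard as disjoint. The site is \emph{free} in a pattern if:
\begin{itemize}
\item the tube of $I_t$, taken in $\wX$, embeds in $Y$;
\item every face of $Y$ touching the tube of $I'_t$ belongs to the tube of $I_t$, and belongs neither to $S$ nor to the tubes of the parts of the curves outside $I_t$.
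\end{itemize}
At a free site we can \emph{switch} between the cut and uncut states, by gluing the two half-tubes as in $\wX$ or by separating them. This changes $Y$ only within bounded distance of $t$. The new complex is convex, and is still the hull of $S$ and the tubes. Gluing lowers both $\chi(Y)$ and $|\mathcal C|$ by one. So switching preserves $k$, $S$, the automorphism group and the set of free sites.

Switching also preserves cleanness. Let $Y_0$ and $Y_1$ be the hulls of the tubes in the cut and uncut states. As $Y_0$ maps to $Y_1$, a tangle in $Y_0$ gives one in $Y_1$. Conversely, let $\Lambda<\pi_1(Y_1)$ be a tangle. The $d_c$-geodesics joining its limit points lie in the universal cover of $Y_1$. Suppose that one of them passes near a lift of $t$. Then all three sides of some ideal triangle with vertices in the limit set pass within $O(L)$ of that lift. Since $L=o(D)$, all three run through the lifted tube of $I'_t$. This is impossible, because the tube separates the universal cover and two of the three vertices lie on the same side. Hence $\Lambda$ is carried by the part common to $Y_0$ and $Y_1$.

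The patterns thus fall into \emph{classes}. A class with $a$ free sites consists of $2^a$ patterns $Y_\tau$, indexed by $\tau\in\{0,1\}^a$.

\begin{lem}\label{cancel}
A class with excess $k$ and $a$ free sites contributes $O(2^{|S|}n^{-k-ca})$ to \eqref{patterns}.
\end{lem}

\begin{proof}
Its contribution is $\pm\frac{\mathrm m(S)}{|\mathrm{Aut}|}n^{-k}\sum_\tau(-1)^{|\tau|}n^{-\chi(Y_\tau)}\E\emb(Y_\tau)$. Form one cell complex from the common part of the $Y_\tau$ and both versions of a neighbourhood of each free site. It contains all the $Y_\tau$, and the presence of a given closed cell in $Y_\tau$ depends on at most one coordinate of $\tau$. So a function of degree less than $a$ is a polynomial of degree less than $a$ in $\tau$, and its alternating sum vanishes. Apply Proposition \ref{embed} with $J=\max(a-1,0)$.
\end{proof}

\subsection{Counting classes}
We represent each class by the pattern in which all free sites are cut. We record an arc by its homotopy class between vertices nearest to its ends, which we call \emph{marked}. The cover $\wY$, the complex $S$ and the cyclic lists of arcs determine $\bg$. They also determine the pattern, up to $\prod_i\ell(\gamma_i)/\ell(\gamma_{i*})$ choices of parametrization. To bound $\|A_k\|_x$, we must therefore sum
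\begin{equation}\label{weight}
2^{|S|}n^{-k-ca}\prod_i\frac{\ell(\gamma_i)}q\,w(\gamma_i)
\end{equation}
over these data. By Theorem \ref{LL}(1), if a curve is divided into $m$ pieces with labels $u_1,\dots,u_m$, at vertices lying within bounded distance of it, then its weight $w$ is at most $C^m\prod G(u_i)$.

The excess is additive, a component contributing its number of arcs minus its Euler characteristic. This is nonnegative. It vanishes only for \emph{segments}, which are discs with one arc, and \emph{circles}, which are annuli with no arc. Neither contains a face of $S$. The other components form the \emph{main part}.

\subsubsection{Segments and circles}
A segment is the tube of its arc. It has no interior site, as such a site would be free and uncut. So it has length at most $2D$, and there are $e^{CD}$ possible labels. A cut between two different segments is free. A chain of $t\ge1$ segments thus has total weight at most $e^{CDt}n^{-c(t-1)}$.

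It follows that a curve made only of segments contributes a factor $O(n^{-1/4})$ to the sum of \eqref{weight}, because of the factor $\ell(\gamma_i)/q$. It also follows that summing over the possibly empty chain after each arc of the main part costs a factor $e^{CD}$.

A circle is given by a conjugacy class $[u]$ and the winding numbers of its $r'$ curves. If the total winding is one, the curve is short, since otherwise its sites would be free. This case contributes $O(n^{-1/4})$. Otherwise, \eqref{sums} bounds the contribution by $C\sum_{l\le xq}(l+1)^{-1}((l+1)/q)^{r'}\lesssim x^{r'}$. Circles with total winding at least three, or with length $O(n^{1/4})$, contribute $O(n^{-1/13})$.

\subsubsection{Gates}
We turn to the main part, for which we keep the notation $Y$, and assume $k\ge1$. Let $j=k+\chi(Y)$ be its number of arcs. Then $j\le2k$ and $\chi^-(Y)\le k$.

Fix an ideal triangle centred at $o$ and translate it to each marked vertex. In each component of $\wY$, take the $d_h$-convex hull of these triangles and of the limit set. The union $K$ of the resulting cores has at most $6j$ spikes and area $O(k)$. By Lemma \ref{bands}, it has at most $3k+15j$ bands, and the marked vertices lie in its thick part. The arcs and closed curves, straightened for $d_h$, lie in $K$, and they cross completely any band that they enter.

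Let $M=C\log^C(k+2)$ be the bound of Proposition \ref{green} for $Ck$, and let $\epsilon=c/M$ with $c$ small. For a finite band $b$, let $u_b$ be the label of a path along $b$ between vertices near its two ends. Call $b$ a \emph{gate} if:
\begin{itemize}
\item it is crossed at least twice;
\item it is not entered by the cores of the tangles defining $S$;
\item it has length at least $C\log M$, so that $G(u_b)\le\epsilon$.
\end{itemize}

Consider a band of length greater than $CD$ which is not a gate. No core of a tangle enters it, so it is crossed at most once. If it were crossed once, Lemma \ref{tube} applied in the universal cover would give a free uncut site in its middle. So it is not crossed. By Lemma \ref{tube} again, the universal cover of the corresponding component of $Y$ avoids the middle of each lift of this band, and so lies on one side of it. The other side is simply connected and contains no marked vertex. We delete all such bands, with everything that lies beyond them. Let $K^\circ$ be what is left after also removing the gates.

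\subsubsection{The spine}
Leave closed components aside for a moment. Triangulate $K^\circ$ as in Lemma \ref{bands}, dividing the remaining bands into unit pieces. Collapse it to a graph through the marked vertices and the ends of the gates, and add the central line of each gate. Attach a leaf for each end of an arc, prune all other leaves, and suppress vertices of degree two. We obtain a graph $\Sigma$, homotopy equivalent to $\wY$. After moving its vertices to nearby vertices of $\wY$, its edges have labels $u_e\in\Gamma$. The labelled graph determines $\wY$, the marked vertices, $K$ and its bands.

The graph $\Sigma$ has $2j$ leaves and its other vertices have degree at least three. So at most $2j-3\chi(\Sigma)\le3k-j$ of its edges are not incident to a leaf. An edge incident to a leaf is crossed exactly once, so it contains no gate. Let $h$ be the number of edges that contain a gate, and put
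\[
\delta=3k-h\ge j,\qquad N_0=k+D\delta.
\]
At most $3k+15j-h\le16\delta$ bands are not gates. Hence $O(N_0)$ faces lie within bounded distance of $K^\circ$, and $\Sigma$ has length $O(N_0)$ outside the gates. In particular, $|S|\lesssim N_0$. By Theorem \ref{LL}(1),
\begin{equation}\label{gates}
\prod_{\text{gates}}G(u_b)^2\le e^{CN_0}\prod_{e\text{ contains a gate}}G(u_e)^2.
\end{equation}

\subsubsection{Summing over the curves}
Fix the labelled spine and the closed components. There are $e^{CN_0}$ choices for the set of gates, for $S$, and for the set $Y^\circ$ of faces of the tubes within bounded distance of $K^\circ$. Fix these too. Let $A$ be the set of $O(k)$ vertices of $Y^\circ$ that are near a marked vertex or an end of a gate. Let $G^\circ(y,y')$ be the sum of $G(u)$ over the labels of paths in $Y^\circ$ from $y$ to $y'$.

If these choices occur at all, then $Y^\circ$ lies in a clean convex complex $Y'\subset Y$, namely the hull of the tubes. Since $Y'$ is $\pi_1$-injective in the surface $\wY$, we have $\chi^-(Y')\le\chi^-(Y)\le k$. Proposition \ref{green} gives $\|G^\circ\|\le M$ on $\ell^2(A)$, and $G^\circ(y,y)\le M$ at every vertex.

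Each arc or closed curve is a succession of passages through gates and of paths in $Y^\circ$. A gate crossed $m\ge2$ times contributes $G(u_b)^m\le(G(u_b)/\epsilon)^2\epsilon^m$. We extract the factor $\prod_b(G(u_b)/\epsilon)^2$, and give weight $\epsilon$ to each passage. The matrix $J$ counting passages between vertices of $A$ has bounded norm. So the total weight of the arcs between two vertices is bounded by the corresponding entry of
\[
P=C\sum_{m\ge0}G^\circ(C\epsilon JG^\circ)^m,\qquad\|P\|\lesssim M.
\]
Taking traces, the total weight of an uncut closed curve is $O(N_0M)$.

There are at most $4^j$ ways to divide the ends of arcs into initial and final ones. Given the multisets of initial and final vertices, the sum over ordered lists of $j$ arcs is $\langle\mathbf 1_{\mathcal I},P^{\otimes j}\mathbf 1_{\mathcal I'}\rangle$, where $\mathcal I,\mathcal I'\subset A^j$ are the sets of their orderings. This is at most $j!\,(CM)^j$. There are at most $C^k$ ways to distribute the list among the curves, and the chains of segments cost $e^{CDj}$. With \eqref{gates}, the sum of $2^{|S|}n^{-ca}\prod w(\gamma_i)$ for a fixed spine is at most
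\begin{equation}\label{fixedspine}
e^{CN_0}M^{Ck}k^j\prod_{e\text{ contains a gate}}G(u_e)^2.
\end{equation}

\subsubsection{Summing over spines}
A connected graph with $m$ edges and Euler characteristic $\chi$ is a spanning tree together with an unordered list of $1-\chi$ edges. There are at most $C^mm^{\max(-\chi,0)}$ such graphs. Lemma \ref{hull}(2) gives the same type of bound for closed components, on which the marked vertices can be placed in $C^k$ ways. So there are at most $C^kk^{k-j+c_0}$ choices for the unlabelled spine and the closed components. Here $c_0\le\min(k,j)\le\min(k,\delta)$ is the number of components that are trees.

The edges without gates have total length $O(N_0)$, so they have $e^{CN_0}$ labellings. The other $h$ edges have total length $O(xq+N_0)$, because the curves cross every gate. With $s=\min(1,k/(xq))$, \eqref{sums} gives
\[
\sum_{(u_e)}\prod_eG(u_e)^2\le e^{Cs(xq+N_0)}\Big(\sum_uG(u)^2e^{-s|u|}\Big)^h\le e^{CN_0}s^{-h}.
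\]
We combine this with \eqref{fixedspine}, the bound $\ell(\gamma_i)/q\le x$, and the factors from segments and circles. For given $k\ge1$ and $\delta$, the sum of \eqref{weight} is at most
\begin{equation}\label{final}
x^r\,n^{-k}\,M^{Ck}\,e^{C(k+D\delta)}\,k^{k+\min(k,\delta)}\max(1,xq/k)^{3k-\delta}.
\end{equation}

\begin{proof}[End of the proof of Theorem \ref{comb}]
For $k=0$, part (1) follows from the bounds on segments and circles. For $1\le k\le n^{1/10}$, we have $M^{Ck}\le C^kk^{k/5}$ and $e^{CD}k^2/q\le n^{-1/10}$. Hence \eqref{final} is at most
\[
(Cx)^{3k+r}k^{-9k/5}n^{-\delta/10}.
\]
For $n^{1/10}<k\le n^{0.37}$, it is at most $n^{o(k)}\max(k^{-1},k^2/n)^k$. Summing over $\delta\le3k$ proves (1).

For (2), fix $k$. The classes with $\delta\ge1$ contribute $O_k(n^{-c})$. So do those with a curve made of segments, or with a circle that is not generic. Suppose that $\delta=0$. Then $j=0$, there is no closed component, and all $3k$ bands are gates. The thick part consists of discs, so $S$ is empty. Requiring one gate to be shorter than $n^{1/4}$ gains a factor $O_k(n^{1/4}/q)$ in the sum over spines. Requiring a longer gate to be crossed three times gains $\exp(-cn^{1/4})$. The classes that remain are generic configurations.

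Conversely, take a generic configuration, and let $Y$ be the hull of its tubes. In each band, the two $d_c$-geodesics come so close that their tubes meet. Hence $Y$ carries the fundamental group of the cover, and no site is free. The core of any non-cyclic subgroup crosses a band of length at least $n^{1/4}$, so $Y$ is clean. The configuration therefore forms a class by itself, with no cuts, no automorphisms and $S=\emptyset$. By Proposition \ref{embed}, it contributes $n^{-k}(1+O(n^{-c}))$. This proves (2).
\end{proof}

\end{document}
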